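\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb R}
\def\cH{\mathbf H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\one{\mathbf 1}
\def\vep{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\title{Optimal regularity of the freezing time in the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the optimal regularity of the free boundary in the obstacle formulation of the supercooled Stefan problem, in every dimension. Engelstein, Kim and Munoz proved that the freezing time is $C^1$ and asked whether it is $C^{1,\alpha}$. We show that it is $C^2$, that its Hessian has modulus of continuity $C/\log\log(1/r)$, and that this modulus cannot be improved.

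We also show that every singular point has a time-dependent blow-up, which is an explicit function of the Hessian. Finally, in a connected domain, either all of the liquid freezes at a single instant or the singular set has parabolic dimension at most $d-1$.
\end{abstract}
\maketitle

\section{Introduction}

The supercooled Stefan problem $\eta_t-\Delta\eta=(\one_{\{\eta>0\}})_t$ describes the freezing of a liquid at temperature $-\eta\le0$. In the interior of the region that freezes in finite positive time, the function $w=\int_t^\infty\eta$ solves
\begin{equation}\label{eq}
\Delta w-w_t=\one_{\{w>0\}},\qquad w\ge0,\qquad w_t\le0,\qquad \{w>0\}=\{w_t<0\}.
\end{equation}
We refer to \cite{CKM,EKM} for this reduction and the weak solutions to which it applies. Here a \emph{solution} is a locally bounded solution of \eqref{eq}. The \emph{ice} is the set $K=\{w=0\}$, and $\eta=-w_t$ in $\{w>0\}$, $\eta=0$ on $K$.

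The free boundary $\partial\{w>0\}$ is smooth outside a closed singular set $\Sigma$ \cite{CPS}. At $(x_0,t_0)\in\Sigma$ there is a unique blow-up \cite{Bla,LM}:
\begin{equation}\label{blow}
r^{-2}w(x_0+rx,t_0+r^2t)\to p(x,t)=-mt+\tfrac12Ax\cdot x\quad(t\le0),\qquad m\ge0,\ A\ge0,\ m+\tr A=1.
\end{equation}
For melting ice, the fine structure of $\Sigma$ was obtained by Figalli, Ros-Oton and Serra \cite{FRS}. The supercooled theory in general dimension is due to Engelstein, Kim and Munoz \cite{EKM}, following one-dimensional work of Munoz \cite{Mun}. They proved that locally $\{w>0\}=\{t<s(x)\}$, where the \emph{freezing time} $s$ is $C^1$ and its critical points correspond to $\Sigma$. They noted that $s$ need not be $C^{2,\alpha}$, and asked whether it is $C^{1,\alpha}$. (A $C^1$ theorem for the thin melting problem has since appeared in \cite{CCT}.) Our first result closes this gap.

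\begin{thm}\label{T1}
Let $w$ be a solution in $\Omega\times(0,T)$, $\Omega\subset\R^d$ open, and let $(x_0,t_0)$ be a free boundary point. There are a small ball $B$ centered at $x_0$ and a constant $C$, depending on $w$ and $x_0$, such that $s\in C^2(B)$ and
\begin{equation}\label{mod}
|D^2s(x)-D^2s(y)|\le\frac{C}{\log\log(1/|x-y|)},\qquad x\neq y\in B.
\end{equation}
In every dimension there is a solution for which \eqref{mod} fails if the right-hand side is replaced by any modulus that is $o\big(1/\log\log(1/|x-y|)\big)$.
\end{thm}

The double logarithm is the one found by Herrero and Vel\'azquez \cite{HV} for certain one-dimensional singularities. Theorem \ref{T1} says that no singularity, in any dimension, is worse.

Our second result identifies the Hessian on $\Sigma$. For a symmetric matrix $M\ge0$, set
\begin{equation}\label{pM}
k_M(\sigma)=\frac{e^{-\sigma}}{\sqrt{\det(I+2\sigma M)}},\qquad p_M(x,t)=\int_0^\infty k_M(\sigma)\Big(\tfrac12M(I+2\sigma M)^{-1}x\cdot x-t\Big)d\sigma .
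\end{equation}

\begin{thm}\label{T2}
If $(x_0,t_0)\in\Sigma$, then $\nabla s(x_0)=0$, $M:=D^2s(x_0)\ge0$, and the blow-up \eqref{blow} is $p_M$. In particular $m>0$ and $\ker A=\ker D^2s(x_0)$.
\end{thm}

In \cite{EKM}, stationary blow-ups ($m=0$) were excluded when $\dim\ker A\in\{0,d-1\}$, and the remaining ones were shown to form a set of parabolic dimension at most $d-2$. Theorem \ref{T2} shows that there are none. It also shows that $s$ has no nondegenerate saddles or maxima.

We turn to jumps. By \cite[Thm.~1.3]{EKM},
\begin{equation}\label{dimE}
\dim_{\rm par}(\Sigma\setminus\Sigma_d^\infty)\le d-1,
\end{equation}
where $\dim_{\rm par}$ is Hausdorff dimension for the metric $|x|+|t|^{1/2}$. Here $\Sigma_d^\infty$ consists of singular points with
\begin{equation}\label{inf}
\sup_{B_r(x_0)\times(t_0-r^2,t_0]}|w-(t_0-t)|=O(r^k)\quad\text{for every }k
\end{equation}
(see \cite[Sec.~8]{EKM}). That theorem confines $\Sigma_d^\infty$ to a zero-dimensional set of times, and it excludes partial jumps when $\Omega=\R^d$. We remove the latter hypothesis.

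\begin{thm}\label{T3}
Let $w$ be a bounded solution in $\Omega\times(0,T)$, with $\Omega$ connected. Then either $\partial\{w>0\}=\Omega\times\{t_0\}$ for some $t_0$, or $\Sigma_d^\infty=\emptyset$ and $\dim_{\rm par}\Sigma\le d-1$.
\end{thm}

The first alternative occurs for $w=(t_0-t)^+$ and for \cite[Example 9.1]{EKM}. The bound $d-1$ is attained by the example of Section \ref{sec:ex}.

\subsection{Main ideas of the proofs}
We first show that $\partial_{\xi\xi}w\ge-\mu\eta$ for space-time directions $\xi$, which makes $s$ semiconvex. This inequality improves itself. If $g=\partial_{\xi\xi}w+\mu\eta$, then
\[
\mu\,w_{tt}=-\partial_tg-\partial_{\xi\xi}\eta ,
\]
and both terms on the right are small when $g$ is small. So the best constant $\mu$ drops at every scale at which $\eta$ drops. At a stationary singular point $\eta\to0$, which forces $\mu\to0$. A monotone Gaussian average then gives a contradiction.

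Near a singular point with $m>0$, we follow $w-p$ in similarity variables, centered at an arbitrary nearby free boundary point. We use a Hermite decomposition, as in \cite{FK,HV}, together with the sign behind Monneau-type monotonicity formulas \cite{Bla,FRS}. We find that $w$ can leave $p$ only through the modes of degree $0$ and $1$. At the scale where it leaves, $w$ is close to an explicit solution whose freezing time is a quadratic polynomial. These are the classical crystals of Ivantsov, Ham, and Horvay--Cahn \cite{Iva,Ham,HC}. Comparison with paraboloids is also the theme of the elliptic work \cite{EFW}.

Theorem \ref{T3} is a space-like unique continuation statement, in the spirit of \cite{EFV}. It rests on Poon's frequency \cite{Poon}, in the form used in \cite{FRS,EKM}.

\subsection{Outline of the paper}
Section \ref{sec:pre} collects known facts. Section \ref{sec:semi} proves semiconvexity, and Section \ref{sec:stat} excludes stationary profiles. The explicit solutions appear in Section \ref{sec:quad}. Section \ref{sec:reg} proves \eqref{mod} and Theorem \ref{T2}, and Section \ref{sec:inf} proves Theorem \ref{T3}. Section \ref{sec:ex} shows that \eqref{mod} is optimal.

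\section{Preliminary facts}\label{sec:pre}

\subsection*{Notation}
We write $\cH=\Delta-\partial_t$, $Q_r=B_r\times(-r^2,r^2)$ and $Q_r^-=B_r\times(-r^2,0]$. For $t<0$, let $G(x,t)=(4\pi|t|)^{-d/2}e^{-|x|^2/4|t|}$. The set of polynomials in \eqref{blow} is $\cP$. To \emph{rescale by $r$} is to replace $w$ by $r^{-2}w(rx,r^2t)$. This replaces $s$ by $r^{-2}s(rx)$ and preserves $D^2s$.

\subsection{The parabolic obstacle problem}
We use the following results.
\begin{itemize}
\item[(F1)] \cite{CPS} The functions $D^2w$ and $w_t$ are locally bounded in terms of $\sup w$. If $X\in\overline{\{w>0\}}$, then $\sup_{Q_r^-(X)}w\ge c_dr^2$ (nondegeneracy).
\item[(F2)] \cite{CPS,Bla} A free boundary point is either singular, and then \eqref{blow} holds, or regular, with blow-up $\frac12(x\cdot e)_+^2$. Near a regular point the free boundary is a smooth graph in a spatial direction, and $w$ is smooth up to it.
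\item[(F3)] \cite[Lem.~3.2, Props.~3.3, 3.4]{EKM} Locally, $|\nabla w|\le C\eta$, and $w_{tt}\ge-C$ in distributions. Near each free boundary point, $\{w>0\}=\{t<s(x)\}$ with $s$ Lipschitz.
\end{itemize}
By (F2) and (F3), $s$ is smooth with $\nabla s\ne0$ at regular points. If $w_1,w_2\ge0$ solve $\cH w=\one_{\{w>0\}}$, then $|w_1-w_2|$ is subcaloric. In particular, solutions of quadratic growth are unique forward in time.

\subsection{Similarity variables}\label{ss:sim}
Let $w$ be a solution in $Q_2$, with $(0,0)\in\partial\{w>0\}$ and $|D^2w|+|w_t|\le\Lambda$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$. Given $p\in\cP$ and $r=e^{-\tau}\le\frac12$, put
\[
v(y,\tau)=r^{-2}[\zeta(w-p)](ry,-r^2),\qquad \chi(y,\tau)=\zeta(ry)\one_K(ry,-r^2).
\]
Then $v$ grows at most quadratically in $y$, uniformly in $\tau$, and
\begin{equation}\label{veq}
v_\tau=(2-\cL)v+2\chi+F,\qquad \cL=-2\Delta+y\cdot\nabla,
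\end{equation}
where $F$ is bounded and supported in $\{|y|\ge1/(2r)\}$. We use the norm and inner product of $L^2(\gamma)$, where $d\gamma=G(y,-1)dy$. All errors caused by the cutoff are $O(E)$, with $E(\tau)=\exp(-c_0e^{2\tau})$ and $c_0=1/100$.

The operator $\cL$ is self-adjoint with eigenvalues $k=0,1,2,\dots$. Its $k$-th eigenspace consists of the traces at $t=-1$ of the $k$-homogeneous caloric polynomials. Write $v_k$ for the corresponding component, $v_-=v_0+v_1$ and $v_+=\sum_{k\ge3}v_k$.

Where $\chi\ne0$ we have $v=-\chi\,p(y,-1)\le-m\chi$. Also $\chi\in\{0,1\}$ for $|y|\le1/(2r)$. Together with H\"older's inequality, this gives
\begin{equation}\label{sign}
\langle\chi,v\rangle\le-m\|\chi\|^2,\qquad m\|\chi\|\le\|v\|,\qquad\|\chi_-\|\le C\|\chi\|^{3/2}+CE.
\end{equation}
Since $|w-p|$ is subcaloric for $t<0$, comparison with the heat flow from time $-r^2$ and Cauchy--Schwarz give
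\begin{equation}\label{sup}
\sup_{Q^-_{r/2}}|w-p|\le Cr^2\big(\|v(\tau)\|+E(\tau)\big).
\end{equation}

\section{Semiconvexity of the freezing time}\label{sec:semi}

The next lemma adapts a barrier argument of Caffarelli \cite{Caf}, also used in \cite[Lem.~3.2]{EKM}.

\begin{lem}\label{L:bar}
Let $w$ be a solution near $\overline{Q_r}$, with $w\le\Lambda r^2$ in $Q_r$. Let $\xi\in\R^{d+1}$, $\mu\ge0$, and $f=\partial_{\xi\xi}w+\mu\eta$ in $\{w>0\}$. Then $f$ is bounded below in $Q_r\cap\{w>0\}$, uniformly for bounded $\xi$. Moreover, there is $\delta_0=\delta_0(d,\Lambda)>0$ such that if, for some $b>0$,
\[
f\ge b\ \text{ in }Q_r\cap\{w\ge\delta_0r^2\},\qquad f\ge-\delta_0b\ \text{ in }Q_r\cap\{w>0\},
\]
then $f\ge0$ in $Q_{r/2}\cap\{w>0\}$.
\end{lem}

\begin{proof}
We may take $r=1$. Let $f_h=h^{-2}(w(\cdot+h\xi)+w(\cdot-h\xi)-2w)+\mu\eta$. This function is supercaloric in $\{w>0\}$ and has nonnegative lower limit at each point of $K$. Hence $f_h^-$ is continuous and subcaloric.

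The function $\eta$ is bounded, nonnegative and subcaloric, so $\nabla\eta\in L^2_{\rm loc}$. With (F1) and (F3), it follows that $D^2_{x,t}w$ is a locally finite measure. Thus $f_h^-$ is bounded in $L^1_{\rm loc}$, and therefore in $L^\infty_{\rm loc}$, uniformly in $h$. This proves the first claim.

Under the additional hypotheses, dominated convergence and the mean value inequality give $f_h\ge-C_d\delta_0b$ in $Q_{3/4}$ for small $h$. Fix $X_1=(x_1,t_1)\in Q_{1/2}\cap\{w>0\}$. The function
\[
f_h+\frac b{2\Lambda}\Big(\frac{|x-x_1|^2+t_1-t}{2d+1}-w\Big)
\]
is supercaloric in $Q_{1/4}^-(X_1)\cap\{w>0\}$, with nonnegative lower limit on $K$. On the parabolic boundary of the cylinder it is nonnegative where $w\ge\delta_0$, because $f_h\ge b/2$ there for small $h$. Where $w<\delta_0$ it is at least $-C_d\delta_0b+\frac b{2\Lambda}(\frac1{16(2d+1)}-\delta_0)$, which is positive for small $\delta_0$. So $f_h(X_1)\ge0$, and we let $h\to0$.
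\end{proof}

Near a free boundary point, define $s_\ell$ by $w(x,s_\ell(x))=\ell$ for small $\ell>0$. These functions are smooth, and they converge uniformly to $s$ as $\ell\downarrow0$. Differentiating gives
\begin{equation}\label{level}
\nabla s_\ell=\frac{\nabla w}\eta,\qquad\partial_{ee}s_\ell=\frac{\partial_{\xi\xi}w}{\eta},\quad\text{where }\xi=(e,\partial_es_\ell).
\end{equation}

\begin{cor}\label{C:semi}
Locally, $\partial_{\xi\xi}w\ge-C_0|\xi|^2\eta$ in $\{w>0\}$, and $s$ is semiconvex. If $(0,0)\in\Sigma$, then $s(x)\ge-C_1|x|^2$ near $0$.
\end{cor}

\begin{proof}
On the compact set $\overline{Q_r}\cap\{w\ge\delta_0r^2\}$, $\eta$ has a positive lower bound. So Lemma \ref{L:bar} applies to all unit vectors $\xi$ once $\mu=C_0$ is large. By \eqref{level} and (F3), the $s_\ell$ are uniformly semiconvex, and hence so is $s$.

The directional derivative $s'(0;e)$ is therefore continuous in $e$, and $s(x)\ge s'(0;x)-C_1|x|^2$. If $s'(0;e)<0$, then $w(re,-r^2)=0$ for small $r$, so the blow-up vanishes at $(e,-1)$. This cannot happen for a nonempty open set of directions $e$, because $m+\tr A=1$. Hence $s'(0;\cdot)\ge0$.
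\end{proof}

\section{Stationary blow-up profiles}\label{sec:stat}

\begin{prop}\label{P:stat}
At every singular point, $m>0$.
\end{prop}

\begin{proof}
Suppose that $(0,0)\in\Sigma$ has blow-up $p=\frac12Ax\cdot x$. By forward uniqueness, the rescalings of $w$ converge to $p$ locally uniformly in $\R^d\times\R$. All radii below are small, and constants are independent of them.

\emph{Step 1: Harnack inequalities.} Let $\mathcal U=\{p>0\}\cup\{t<-C_1|x|^2\}$. By Corollary \ref{C:semi}, each compact subset of $\mathcal U$ lies in the positivity set of all sufficiently small rescalings. Every point of $\overline{Q_{1/4}}\cap\{p>0\}$ can be joined to $(0,-1/4)$ by a path in $\mathcal U\cap Q_2$ along which $t$ strictly decreases.

Put $\mathcal C_r=Q^-_{\sigma r}(0,-r^2)$, with $\sigma>0$ small and fixed, and $\mathcal B_r=Q_{r/4}\cap\{w\ge\delta_0(r/4)^2\}$. For every nonnegative caloric function $g$ in $Q_{2r}\cap\{w>0\}$, Harnack's inequality gives
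\begin{equation}\label{har}
\sup_{\mathcal C_r}g\le Cg(0,-r^2/4)\le C^2\inf_{\mathcal B_r}g .
\end{equation}

Set $a(r)=\eta(0,-r^2)$ and $\psi=w_{tt}+C_0\eta$. The function $\psi$ is nonnegative and caloric in $\{w>0\}$. In particular $e^{-C_0t}\eta$ is nonincreasing in $t$. So for $(x,t)\in Q_r$ we have $\eta(x,t)\le C\eta(x,-(2C_1+2)r^2)$. Using Harnack's inequality in $\{t<-C_1|x|^2\}$, we obtain
\begin{equation}\label{abd}
\sup_{Q_r}\eta\le Ca(r),\qquad C^{-1}a(r)\le a(r/2)\le Ca(r),\qquad a(r)\ge r^N
\end{equation}
for some $N$. The limit $a(0^+)$ exists by monotonicity, and it is zero because $w(0,t)=o(|t|)$.

Let $\kappa(r)=r^2\psi(0,-r^2)/a(r)$. This function is bounded, by interior estimates for $\eta$ in $\mathcal C_r$. Since $r(\log a)'=2\kappa-2C_0r^2$,
\begin{equation}\label{div}
\int_0\kappa(r)\frac{dr}r=\infty .
\end{equation}

\emph{Step 2: the semiconvexity constant tends to zero.} Let $\mu(r)$ be the least $\mu\ge0$ such that
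\[
\partial_{\xi\xi}w+\mu\eta\ge0\ \text{ in }Q_r\cap\{w>0\}\quad\text{for all }\xi=(e,\theta)\text{ with }|e|=1,\ |\theta|\le r .
\]
It is bounded and nondecreasing in $r$. Suppose that $\mu_*:=\mu(0^+)>0$. Constants in this step may depend on $\mu_*$.

Fix $\xi=(e,\theta)$ with $|\theta|\le r$. Let $\mu=\mu(2r)$, $g=\partial_{\xi\xi}w+\mu\eta$ and $b=g(0,-r^2/4)$. For $|h|\le r$, the defining inequality in the direction $(e,\theta+h)$ gives $0\le g-2h\partial_\xi\eta+h^2\psi$ in $Q_{2r}\cap\{w>0\}$. Take $h=\pm\lambda r$ with $\lambda\in(0,1]$, and apply \eqref{har} to $g$ and $\psi$. We get
\[
r\sup_{\mathcal C_r}|\partial_\xi\eta|\le Cb/\lambda+C\lambda\kappa(r/2)a(r).
\]
Now evaluate the identity $\mu w_{tt}=-\partial_tg-\partial_\xi(\partial_\xi\eta)$ at $(0,-r^2)$. Interior estimates in $\mathcal C_r$ for the caloric functions $g$ and $\partial_\xi\eta$, together with $|\theta|\le r$, yield
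\[
\mu_*\kappa(r)a(r)\le Cb/\lambda+C\lambda\kappa(r/2)a(r)+Cr^2a(r).
\]
Fixing $\lambda$ small, we obtain
\[
b\ge c\,a(r)\Gamma(r),\qquad\Gamma(r):=\big(\kappa(r)-\tfrac12\kappa(r/2)-Cr^2\big)_+ .
\]

By \eqref{har}, $g\ge c\,a(r)\Gamma(r)$ on $\mathcal B_r$. Also $g\ge0$ and $\eta\le Ca(r)$ in $Q_{r/4}\cap\{w>0\}$. So if $\Gamma(r)>0$, Lemma \ref{L:bar} applies in $Q_{r/4}$ to $g-c'\Gamma(r)\eta$. Here $c'>0$ is a small constant, chosen also so that $c'\Gamma\le\mu_*$. As $\xi$ was arbitrary,
\[
\mu(r/8)\le\mu(2r)-c'\Gamma(r).
\]
Thus $\int_0\Gamma\,dr/r<\infty$. Since $\kappa$ is bounded, it follows that $\int_\rho^{r_0}\kappa\,dr/r\le\frac12\int_\rho^{r_0}\kappa\,dr/r+C$, uniformly in $\rho$. This contradicts \eqref{div}. Hence $\mu(0^+)=0$.

\emph{Step 3: $s(x)\ge-o(|x|^2)$.} Suppose that $s(\rho e)\le-\vep\rho^2$ for a fixed $\vep\in(0,1)$, some unit vector $e$, and an arbitrarily small $\rho$. The function
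\[
\sigma\mapsto s(\sigma e)+\tfrac\vep2\sigma^2+\tfrac\vep4\rho\sigma
\]
vanishes at $0$, is positive for small $\sigma>0$, and is negative at $\rho$. So it has an interior maximum in $(0,\rho)$, and the same is true with $s_\ell$ in place of $s$ when $\ell$ is small. At the latter maximum, $|\partial_es_\ell|\le2\rho$, $|s_\ell|\le C\rho$ and $\partial_{ee}s_\ell\le-\vep$. By \eqref{level}, $\mu(C\sqrt\rho)\ge\vep$, contradicting Step 2.

\emph{Step 4: conclusion.} Let $L=\ker A$, let $\Pi$ be the orthogonal projection onto $L$, and let $\mathcal D=2\Delta_L-\Delta$. Consider $(x,t)\in K$ near the origin with $t<0$. Step 3 gives $|t|=o(|x|^2)$. Also $w(x,0)=0$, so $p(x)=o(|x|^2)$ and $|x-\Pi x|=o(|x|)$. At such points,
\[
\mathcal DG=\Big(\frac{2|\Pi x|^2-|x|^2}{4t^2}-\frac{2\dim L-d}{2|t|}\Big)G\ge0 .
\]
Let $\zeta$ be a cutoff with sufficiently small support, equal to $1$ near $0$, and set $Y(t)=\int\zeta(w-p)\,\mathcal DG\,dx$. Since $\mathcal DG$ solves the backward heat equation,
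\[
Y'=\int\zeta\one_K\mathcal DG\,dx+O(e^{-c/|t|})\ge-Ce^{-c/|t|}.
\]
By \eqref{blow}, $Y(0^-)=0$. Therefore $Y(t)\le Ce^{-c/|t|}$.

On the other hand, $\mathcal Dp=-1$ and $\Delta w=1-\one_K-\eta$. By Step 2, almost everywhere near the origin,
\[
\mathcal D(w-p)=2\Delta_Lw+\eta+\one_K\ge\eta/2 .
\]
Integrating by parts and using Harnack's inequality, we find $Y(-r^2)\ge c\,a(r)-Ce^{-c/r^2}$. This contradicts $a(r)\ge r^N$.
\end{proof}

\section{Solutions with a quadratic freezing time}\label{sec:quad}

We need the solutions of \cite{Iva,Ham,HC} in a form that covers all convex quadratics at once. Let $q(x)=\frac12Mx\cdot x+\beta\cdot x+\alpha$ with $M\ge0$, and put
\[
q_\sigma(x)=\min_z\Big(q(z)+\frac{|x-z|^2}{4\sigma}\Big)=q(x)-\sigma(I+2\sigma M)^{-1}\nabla q(x)\cdot\nabla q(x),
\]
\[
w_q=\int_0^\infty k_M(\sigma)(q_\sigma-t)_+\,d\sigma,\qquad P_q=\int_0^\infty k_M(\sigma)(q_\sigma-t)\,d\sigma .
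\]

\begin{lem}\label{L:quad}
\begin{itemize}
\item[(i)] The function $w_q$ solves \eqref{eq} in $\R^d\times\R$, with freezing time $q$. If $\alpha=0$ and $\beta=0$, then $w_q=p_M\in\cP$ for $t\le0$.
\item[(ii)] Each $p\in\cP$ with $m\ge m_0>0$ equals $p_M$ for some $M\ge0$, and any such $M$ satisfies $|M|\le C(m_0)$.
\item[(iii)] Given $M$, $b\in\R^d$ and $b_0\in\R$, there are $\beta,\alpha$ with $P_q=p_M+b\cdot x+b_0$. They are bounded in terms of $|M|,|b|,|b_0|$.
\item[(iv)] If $\nu>0$ and $\nu|\beta|^2\le\frac12$, then $0\le w_q-P_q\le\frac2\nu e^{\nu(t-\alpha-\beta\cdot x)}$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\partial_\sigma q_\sigma=-|\nabla q_\sigma|^2$, $D^2q_\sigma=M(I+2\sigma M)^{-1}$ and $k_M'=-(1+\Delta q_\sigma)k_M$. So for smooth $f$,
\[
k_M\,\cH\big(f(q_\sigma-t)\big)=-\partial_\sigma\big(k_Mf'(q_\sigma-t)\big).
\]
Integrate in $\sigma$. The choice $f(z)=z$ gives $\cH P_q=1$, and approximating $f(z)=z_+$ gives $\cH w_q=\one_{\{t<q\}}$. Since $q_\sigma\le q_0=q$, both $w_q$ and $-\partial_tw_q$ are positive exactly in $\{t<q\}$. If $\alpha=0$ and $\beta=0$, then $q_\sigma\ge0$. This proves (i).

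For (ii), let $a_1,\dots,a_n$ be the positive eigenvalues of $A$, so that $\sum a_i=1-m<1$. For $\theta\in\R^n$ set
\[
\Psi(\theta)=\int_0^\infty e^{-\sigma}\Big(1-\prod_j(1+2\sigma e^{\theta_j})^{-1/2}\Big)\frac{d\sigma}\sigma .
\]
Then $\Psi\ge0$. Restricting the integral to $e^{-\max\theta_j}<\sigma<1$ shows that $\Psi\ge\max\theta_j-C$. Hence $\Psi(\theta)-\sum a_i\theta_i$ is coercive and has a minimum point $\theta$. Let $M$ have the eigenvectors of $A$, with eigenvalues $e^{\theta_i}$, and $0$ on $\ker A$. The equations $\partial_i\Psi=a_i$ say that $D^2p_M=A$, so $p_M=p$. The bound holds because $m=\int k_M\to0$ as $|M|\to\infty$.

For (iii), the linear part of $P_q$ has coefficient $\big(\int k_M(I+2\sigma M)^{-1}d\sigma\big)\beta$, and this matrix is positive definite. Once $\beta$ is fixed, the constant term is affine in $\alpha$ with slope $m$.

For (iv), use $w_q-P_q=\int k_M(t-q_\sigma)_+$, together with $q_\sigma\ge\alpha+\beta\cdot x-\sigma|\beta|^2$ and $z_+\le e^{\nu z}/\nu$.
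\end{proof}

If solutions $w_j$ converge locally uniformly to $w_q$, then their freezing times converge locally uniformly to $q$. Indeed, $w_q>0$ below the graph of $q$, and nondegeneracy applies above it. Near a regular point we need a linear version of this fact, which follows by the method of \cite{CPS,KN}.

\begin{lem}\label{L:stab}
Given $\Lambda\ge1$, there are $\vep_1,\rho,C>0$ with the following property. Let $q$ be as above, with coefficients bounded by $\Lambda$ and $|\beta|\ge1/\Lambda$. Let $w$ be a solution in $Q_1$ whose freezing time satisfies $s(0)=0$ and $D^2s\ge-\Lambda I$. If $|w-w_q|\le\vep\le\vep_1$ in $Q_1$, then $\|s-q\|_{C^3(B_\rho)}\le C\vep$.
\end{lem}

\begin{proof}
All neighborhoods and constants below depend only on $d$ and $\Lambda$. Rotate so that $\beta=|\beta|e_d$. If $\vep_1$ is small, then $s-q$ is uniformly small near $0$, and by semiconvexity so is $\nabla s-\nabla q$. Hence $\partial_ds\ge c$ near $0$, and the free boundary points there are regular by Corollary \ref{C:semi}. Locally $\{w>0\}=\{x_d>g(x',t)\}$, with $g$ uniformly Lipschitz in $(x',t)$.

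In this domain $\eta>0$ and $\partial_iw$ are caloric and vanish on the graph. Moreover $\eta$ is close to $-\partial_tw_q>0$ at interior reference points. We apply the boundary Harnack principle \cite{ACS}: in a Lipschitz domain, the quotient of such functions is H\"older continuous up to the boundary, with uniform bounds. (By linearity the numerator may change sign.) On the graph $\nabla w/\eta=\nabla s$, so $g$ is bounded in $C^{1,\alpha}$. Schauder estimates for $\nabla w$ and $\eta$ now bound $w$ in parabolic $C^{2,\alpha}$ up to the graph. There $D^2w=n\otimes n$, with $n$ the spatial unit normal. So $\partial_{dd}w\ge c$ in $\{w>0\}$ near $0$.

For a small fixed $\rho_1$, and for $|x'|,|t|$ and $y\ge0$ much smaller than $\rho_1$, define
\[
w^*(x',y,t)=\max_{|x_d|\le\rho_1}\,(x_dy-w).
\]
This partial Legendre transform is $C^{2,\alpha}$ up to $\{y=0\}$, where $w^*=0$ and $w^*_y=g$. It solves the uniformly parabolic equation
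\[
w^*_t=\Delta_{x'}w^*-\frac{1+|\nabla_{x'}w^*_y|^2}{w^*_{yy}}+1 .
\]
Tangential differentiation and Schauder estimates bound all derivatives of $w^*$. The same holds for $w_q^*$.

The difference $w^*-w_q^*$ is bounded by $\vep$, vanishes on $\{y=0\}$, and solves a linear uniformly parabolic equation with uniformly smooth coefficients. So its $C^4$ norm in a smaller half-cylinder is $O(\vep)$. The two graph functions $g$ therefore differ by $O(\vep)$ in $C^3$. Since $g_t=1/\partial_ds\ge c$, so do $s$ and $q$.
\end{proof}

\section{Time-dependent blow-up profiles and regularity of the freezing time}\label{sec:reg}

In this section we use the setting of \S\ref{ss:sim}, and assume also that $\{w>0\}=\{t<s(x)\}$ in $Q_2$ with $D^2s\ge-\Lambda I$. The origin may be regular or singular. We take $p\in\cP$ with $m\ge m_0>0$, and constants depend only on $d,\Lambda,m_0$. We will fix a small $\delta$, and then $\vep_0\ll\delta$. Suppose that
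\begin{equation}\label{hyp}
\|v(\tau_0)\|\le\vep,\qquad e^{-\tau_0}\le\vep,\qquad\vep\le\vep_0 .
\end{equation}
Let $\tau_1\in(\tau_0,\infty]$ be the first later time at which $\|v\|=\delta$, and put $\omega(\tau)=\vep+e^{\tau-\tau_1}$.

\begin{lem}\label{L:trap}
On $[\tau_0,\tau_1)$ we have $\|v\|\le C\omega$ and $\|v_2+v_+\|\le C(\vep+\omega^8)$. Moreover,
\[
\int_{\tau_0}^{\tau_1}\|v-v_2\|^2d\tau\le C,\qquad e^{\tau_1-\tau_0}\ge c\,\vep^{-1/2}.
\]
\end{lem}

\begin{proof}
Let $z=\|v_2+v_+\|$ and $\ell=\|v_-\|$. Note that $E(\tau_0)+\int_{\tau_0}^\infty E\le C\vep^2$. By \eqref{sign},
\[
2\langle v-v_-,\chi\rangle\le-m\|\chi\|^2+\int\chi\,(2|v_-|-m\chi)\,d\gamma .
\]
We have $|v_-(y)|\le C\ell(1+|y|)$. So the last integrand is nonpositive unless $1+|y|\ge c/\ell$ or $|y|\ge1/(2r)$, and the integral is at most $C\ell^{16}+CE$. Now \eqref{veq} and \eqref{sign} give
\begin{align}
\tfrac12(z^2)'+\|v_+\|^2+m\|\chi\|^2&\le C\ell^{16}+CE,\label{z}\\
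\ell'&\ge\ell-C\|\chi\|^{3/2}-CE.\label{l}
\end{align}
The second inequality implies $(\ell^2)'\ge\ell^2-C\|\chi\|^3-CE$. Before time $\tau_1$ we have $\ell+\|\chi\|\le C\delta$. So for $\delta$ small,
\[
(z^2-\ell^2)'+c\big(\ell^2+\|v_+\|^2\big)\le CE .
\]
Integrating,
\begin{equation}\label{int}
z(\tau)^2+c\int_{\tau_0}^\tau\|v-v_2\|^2\le\ell(\tau)^2+C\vep^2 .
\end{equation}
This proves the integral bound, and shows that $\|\chi\|\le C\|v\|\le C(\ell+\vep)$.

By \eqref{l}, we then have $\ell'\ge\ell(1-C\ell^{1/2})\ge\ell/2$ whenever $\ell\ge\vep$. So if $\ell(\tau)>\vep$, then $\ell$ grows exponentially from $\tau$ on, $\tau_1$ is finite, and $\int_\tau^{\tau_1}\ell^{1/2}\le C$. It follows that $\ell(\tau)\le Ce^{\tau-\tau_1}$. In all cases $\ell\le C\omega$, and so $\|v\|\le C\omega$.

Next, \eqref{int} gives $\int_{\tau_0}^\tau\ell^{16}\le C\omega(\tau)^{14}\int_{\tau_0}^\tau\ell^2\le C\omega(\tau)^{16}$. The bound on $z$ follows from \eqref{z}. Finally, $(\|v\|^2)'\le4\|v\|^2+CE$, so $\delta^2\le C\vep^2e^{4(\tau_1-\tau_0)}$.
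\end{proof}

The next proposition is the main estimate. Closeness to $p$ at a single scale determines $D^2s(0)$, with a linear error.

\begin{prop}\label{P:key}
Assume \eqref{hyp}, and let $M\ge0$ satisfy $p_M=p$.
\begin{itemize}
\item[(i)] If $\tau_1<\infty$ and $r_1=e^{-\tau_1}$, then the origin is regular, $|D^2s(0)-M|\le C\vep$, and $|D^3s|\le C/r_1$ in $B_{r_1/C}$.
\item[(ii)] If $\tau_1=\infty$, then the origin is singular. Its blow-up is $p_{M'}$ for some $M'\ge0$ with $|M'-M|\le C\vep$, and $s(x)=\frac12M'x\cdot x+o(|x|^2)$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Rescale by $r_1$. Let $R=\vep^{-1/8}$ and $\mathcal C=B_{R^3}\times(-R^2,1]$. Since $e^{\tau_1-\tau_0}\ge cR^4$, the rescaled cutoff equals $1$ on $B_{R^3}$.

\emph{Step 1: location of the ice.} By \eqref{sup} and Lemma \ref{L:trap}, $|w-p|\le C\rho^2(\vep+1/\rho)\le C\rho$ in $Q_\rho^-$ for $1\le\rho\le4R^3$. As $p\ge m|t|$ for $t\le0$, we deduce that
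\begin{equation}\label{cone}
K\cap\overline{\mathcal C}\subset\mathcal K:=\{t\ge-C_2(1+|x|)\},\qquad C_2\ge1 .
\end{equation}

\emph{Step 2: choice of $q$.} Let $\tau_*=\tau_1-\log R$ and write $R^2v_-(x/R,\tau_*)=b\cdot x+b_0$. Then $|b|\le CR\,\omega(\tau_*)\le C$. For $\rho=e^{\tau_1-\tau}\in[1,R]$, \eqref{cone} gives $\chi_0(\tau)\le Ce^{-c\rho^2}$. Integrating $(\rho^2v_0)'=\rho^2(2\chi_0+F_0)$ over $[\tau_*,\tau_1]$ shows that $|b_0|\le C$.

By Lemma \ref{L:quad}, there is a quadratic $q$ with Hessian $M$, bounded coefficients, and $P_q=p+b\cdot x+b_0$. After enlarging $C_2$, we also have $\{w_q=0\}\subset\mathcal K$.

Let $h$ be the caloric function in $\{t>-R^2\}$ with $h(x,-R^2)=R^2(v_2+v_+)(x/R,\tau_*)$. Thus $h=w-P_q$ on the bottom of $\mathcal C$. Lemma \ref{L:trap} gives $\|(v_2+v_+)(\tau_*)\|\le C\vep$. Orthogonality to affine functions gives $h(0,0)=0$ and $\nabla h(0,0)=0$. The heat kernel representation and the quadratic growth of $v$ now yield
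\begin{equation}\label{h}
|h|\le C\vep(|x|^2+|t|)\ \text{ in }Q_{R/2},\qquad|h|\le C(|x|^2+R^2)\ \text{ in }\overline{\mathcal C}.
\end{equation}

\emph{Step 3: comparison.} Let $\Phi=e^{\lambda^2t}\sum_i\cosh(\lambda x_i)$, a positive caloric function. If $\lambda>0$ is a small constant, then $\Phi\ge ce^{c|x|}$ on $\mathcal K$. Put $U=w-w_q-h$. We make three observations.
\begin{itemize}
\item On $\mathcal K\cap\overline{\mathcal C}$ we have $|h|\le C\vep\Phi$. In $Q_{R/2}$ this follows from the first bound in \eqref{h}. Elsewhere $|x|\ge cR$, and it follows from the second.
\item The lateral boundary of $\mathcal C$ lies in $\mathcal K$, and there $|U|\le CR^6\le C\vep\Phi$.
\item On the bottom of $\mathcal C$, $U=P_q-w_q$. Lemma \ref{L:quad}(iv) with $\nu=2\lambda^2$ gives $|U|\le Ce^{-\lambda^2R^2}\Phi\le C\vep\Phi$, provided $\lambda$ is small.
\end{itemize}
Now $U$ is subcaloric in $\{w>0\}$, and $U\le-h$ on $\{w=0\}$. Likewise $U$ is supercaloric in $\{w_q>0\}$, and $U\ge-h$ on $\{w_q=0\}$. The maximum principle in these two sets gives
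\begin{equation}\label{close}
|w-w_q|\le C\vep\Phi+|h|\quad\text{in }\mathcal C .
\end{equation}
In particular $|w-w_q|\le C\vep$ in $Q_1$.

\emph{Step 4: conclusion.} We claim that $|\beta|=|\nabla q(0)|\ge c$ if $\vep_0$ is small. Otherwise, there is a sequence with $\vep\to0$ and $\beta\to0$ along which $M$ and $\alpha$ converge. Since $s(0)=0$, \eqref{close} forces $\alpha\to0$. By Lemma \ref{L:quad}(i) and \eqref{close}, $w-p\to0$ locally uniformly on $\{t=-1\}$. Quadratic growth then gives $\|v(\tau_1)\|\to0$, whereas $\|v(\tau_1)\|=\delta$.

Lemma \ref{L:stab} therefore gives $\|s-q\|_{C^3(B_\rho)}\le C\vep$. Scaling back proves (i).

(ii) By Lemma \ref{L:trap}, $\|v\|\le C\vep$ for all $\tau\ge\tau_0$. Since $p(\cdot,-1)\ge m_0$, this excludes half-space blow-ups. So the origin is singular, and its blow-up $p'$ satisfies $|p'-p|\le C\vep$. Write $p'=p_{M'}$ and $q'=\frac12M'x\cdot x$. By forward uniqueness, the rescalings of $w$ converge to $w_{q'}$ in $\R^d\times\R$. Hence $r^{-2}s(rx)\to q'(x)$ locally uniformly.

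To compare $M'$ with $M$, consider the solution with freezing time $q'+\beta\cdot x$. For small $\beta\ne0$ it satisfies \eqref{hyp}, with the same $p$ and with $C\vep$ in place of $\vep$. Its origin is regular, by Corollary \ref{C:semi}, so its exit time $\tau_1$ is finite by what we have just shown. Part (i) gives $|M'-M|\le C\vep$, after decreasing $\vep_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} and of \eqref{mod}]
There is nothing to prove at regular points. Let $X_0=(x_0,t_0)$ be singular, with blow-up $p_0$. Its coefficient $m$ is positive by Proposition \ref{P:stat}; call it $2m_0$. After one fixed rescaling, the setting of this section holds at every free boundary point $X=(x,s(x))$ near $X_0$, with the same $\Lambda$. By \eqref{blow} and continuity, \eqref{hyp} holds at all these points, with $p=p_0$, $\vep=\vep_0$ and a common $\tau_0$.

By Proposition \ref{P:key}, $s$ has a second-order Taylor expansion at every $x$ near $x_0$, with a bounded Hessian $H(x)$. At singular points the linear term vanishes, $H(x)\ge0$, and the blow-up is $p_{H(x)}$.

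Let $x,y$ be near $x_0$, with $\rho=|x-y|$ small. Let $v,\tau_1,r_1$ refer to the center $X$ and the polynomial $p_0$, with $r_1=0$ if $\tau_1=\infty$. If $r_1\ge\rho^{1/2}$, then Proposition \ref{P:key}(i) gives $|H(x)-H(y)|\le C\rho^{1/2}$.

Otherwise, let $S=\frac1{10}\log(1/\rho)$, so that $[S,2S]\subset[\tau_0,\tau_1)$. By Lemma \ref{L:trap}, there is $\tau\in[S,2S]$ with $\|(v-v_2)(\tau)\|^2\le C/S$. Write
\[
\tilde p(z):=p_0(z,-1)+v_2(z,\tau)=\tilde m+\tfrac12\tilde Az\cdot z .
\]
Then $\tilde m+\tr\tilde A=1$, $|\tilde A|\le C$, and $\tilde m\ge2m_0-C\delta\ge\frac32m_0$ if $\delta$ was chosen small. Since $p_0(\cdot,-1)+v\ge0$, we have $\|\tilde p^-\|^2\le C/S$.

Let $b\ge0$ be the least number with $\tilde A+bI\ge0$. If $b>0$, then $\tilde p\le-1$ on a unit ball centered at distance $Cb^{-1/2}$ along a corresponding eigenvector. Hence $\|\tilde p^-\|^2\ge ce^{-C/b}$, and
\[
b\le C/\log S .
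\]
Let $p\in\cP$ have Hessian $\tilde A+bI$. Its coefficient $m=\tilde m-db$ is at least $m_0$ for small $\rho$. At the center $X$, \eqref{hyp} holds for this $p$, at time $\tau$, with $\vep=C/\log S$.

The functions $s$ and $w$ are Lipschitz. So moving the center from $X$ to $(y,s(y))$ changes $v(\tau)$ by at most $C\rho e^{2\tau}\le C\rho^{4/5}$. Thus \eqref{hyp} holds at both centers with the same $p=p_M$, and Proposition \ref{P:key} gives
\[
|H(x)-H(y)|\le|H(x)-M|+|M-H(y)|\le\frac C{\log S}\le\frac C{\log\log(1/\rho)} .
\]

In particular $H$ is continuous. On each line, $s$ is continuous and has an everywhere defined, continuous second symmetric derivative. By Schwarz's classical theorem, this is its second derivative. Hence $D^2s=H$ in distributions, and $s\in C^2$.
\end{proof}

\section{Infinite-order contact: the set $\Sigma_d^\infty$}\label{sec:inf}

\begin{prop}\label{P:uc}
There is a universal $\rho_0>0$ with the following property. Let $w$ be as in \S\ref{ss:sim}, and assume \eqref{inf} at the origin. Then $|w+t|\le Ce^{-c/|t|}$ for $x\in B_{\rho_0}$ and small $t<0$.
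\end{prop}

\begin{proof}
Take $p=-t$, and set
\[
I=\|v\|^2,\qquad J=\langle(\cL-2)v,v\rangle,\qquad k=2\|\chi\|^2\le2I .
\]
By \eqref{inf} and the Gaussian decay of $\gamma$, $I$ decays faster than any exponential in $\tau$.

On the ice $v=-\zeta(ry)$. Hence $2\langle\chi,v\rangle=-k$ and $\langle\chi,v_\tau\rangle=O(E)$. The quantities $I$, $J$ and $\|v_\tau\|$ are bounded, by (F1). So \eqref{veq} gives, for almost every $\tau$,
\[
\tfrac12I'=\langle v_\tau,v\rangle=-J-k+O(E),\qquad J'=-2\|v_\tau\|^2+O(E).
\]
Where $I>0$, the frequency $N=J/I$ therefore satisfies
\[
I^2N'=-2\big(\|v_\tau\|^2I-\langle v_\tau,v\rangle^2\big)-2k(J+k)+O(E).
\]
By Cauchy--Schwarz, we conclude that
\begin{equation}\label{freq}
(N_+)'\le CE/I^2,\qquad-2N-4-CE/I\le(\log I)'\le-2N+CE/I .
\end{equation}

Let $\theta=c_0/8$. We claim that $I\le\exp(-\frac\theta2e^{2\tau})$ for all large $\tau$. If not, then $f=\log I+\theta e^{2\tau}$ is unbounded above. So there are arbitrarily large $\tau_*$ at which $f>0$, $f'\ge0$ and \eqref{freq} holds. At such a time, $N(\tau_*)\le\theta e^{2\tau_*}+1$.

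As long as $I\ge\exp(-2\theta e^{2\tau})$, we have $E/I^2\le\exp(-\frac{c_0}2e^{2\tau})$. On such an interval starting at $\tau_*$, \eqref{freq} gives $N\le\theta e^{2\tau_*}+2$ and
\[
(\log I)'\ge-2\theta e^{2\tau_*}-9\ge-4\theta e^{2\tau}.
\]
Thus $\log I+2\theta e^{2\tau}$ is nondecreasing, and the interval is all of $[\tau_*,\infty)$. But then $(\log I)'$ is bounded below, so $I$ decays at most exponentially. This contradiction proves the claim.

On $B_{\sqrt\theta}$ we have $G(x,t)\ge ce^{-\theta/4|t|}$. So the claim gives $\int_{B_{\sqrt\theta}}|w+t|^2dx\le Ce^{-\theta/4|t|}$ for small $t<0$. Since $w$ is Lipschitz in $x$, the result follows with $\rho_0=\sqrt\theta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $\Sigma_d^\infty=\emptyset$, apply \eqref{dimE}. Otherwise, fix $t_0$ such that the set $Z$ of points $x_0\in\Omega$ satisfying \eqref{inf} is nonempty. For $x_0\in Z$ we have $w(x_0,t_0)=0$. Also $w(x_0,t)>0$ for $t<t_0$, by \eqref{inf} and monotonicity in time.

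By Proposition \ref{P:uc}, $Z$ contains a ball around each of its points $x_0$. The radius depends only on the distance from $(x_0,t_0)$ to the boundary of $\Omega\times(0,T)$. So $Z$ is open and closed in $\Omega$, and $Z=\Omega$. Hence $\{w>0\}=\Omega\times(0,t_0)$.
\end{proof}

\section{An example attaining the modulus}\label{sec:ex}

It suffices to treat $d=1$ and extend the solution trivially in the other variables. The example is of the type studied in \cite{HV} and \cite[Prop.~9.4]{EKM}.

Let $w\ge0$ solve $\cH w=\one_{\{w>0\}}$ in $\R\times(0,\infty)$ with initial datum $w_0=\frac1{16}(1-x^2)_+^2$. Since $w_0''\le\frac12$, comparison gives $w_t\le0$. Comparison also shows that $w$ is even, nonincreasing in $|x|$, and at most $(\frac1{16}-t)_+$. By the strong maximum principle, $w_t<0$ in $\{w>0\}$, and $w_x<0$ in $\{w>0\}\cap\{x>0\}$. So $w$ solves \eqref{eq}, and $s$ is maximal at $x=0$.

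Translate time so that $s(0)=0$. The origin is singular because $s'(0)=0$. By Theorem \ref{T2} and maximality, $s''(0)=0$ and the blow-up is $-t$. The following proposition therefore completes the proof of Theorem \ref{T1}.

\begin{prop}
For this solution, $\displaystyle\limsup_{x\to0}\frac{|s(x)|\log\log(1/|x|)}{x^2}\ge\frac1{32}$.
\end{prop}

\begin{proof}
After a fixed rescaling, which does not change the upper limit, we use \S\ref{ss:sim} with $p=-t$. Since $s(x)=o(x^2)$, the function $-w_x$ is positive and caloric in $\{0<x<3|t|^{1/2},\ t<0\}$ near the origin. A Harnack chain gives $-w_x(x,-r^2)\ge r^N$ for $r\le x\le2r$ and some $N$. Moreover $\int(y^2-2)v\,d\gamma=2\int yv_y\,d\gamma$, and $yv_y\le0$ for $|y|\le1/(2r)$. Hence
\begin{equation}\label{low}
\|v_2(\tau)\|\ge ce^{-N\tau}\quad\text{for large }\tau .
\end{equation}

Suppose that $|s(x)|\le x^2/(32\log\log(1/|x|))$ near $0$. If $(ry,-r^2)\in K$, then either $|ry|\ge r^{1/2}$ or $y^2\ge32\log(\tau/2)$. Thus $\|\chi\|\le C\tau^{-4}$. Integrate \eqref{veq} from $\tau=\infty$ for the components $v_-$ and $v_2$, which tend to zero, and forward in time for $v_+$. This gives $\|v\|\le C\tau^{-3}$.

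By \eqref{sup}, a point $(ry,-r^2)\in K$ with $|ry|\le r^{1/2}$ then satisfies $r^2\le Cr^2(1+y^2)\tau^{-3}$. That is, $y^2\ge c\tau^3$. So $\|\chi\|\le Ce^{-c\tau^3}$. Integrating $v_2'=2\chi_2+F_2$ from infinity gives $\|v_2\|\le Ce^{-c\tau^3}$, contradicting \eqref{low}.
\end{proof}

\end{document}
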